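\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\tF}{\mathsf{F}}
\newcommand{\tG}{\mathsf{G}}

\begin{document}

\title{Fully Dynamic Matroid Intersection: The Threshold at $2/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that $2/3$ is the threshold for maintaining an approximate intersection
of two matroids on $n$ elements with truly sublinear query cost per insertion or
deletion. Our main result is that, for every fixed $\eps>0$, a
$(2/3+\eps)$-approximation requires $n^{1-o(1)}$ amortized rank queries per
update. This holds for randomized algorithms that know the update sequence in
advance, so recomputing from scratch is essentially optimal. In contrast, we
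maintain a $(2/3-\eps)$-approximation with $O(\eps^{-3}\sqrt n\log^2 n)$
expected amortized rank queries against an oblivious adversary.

The lower bound rests on a matroid analogue of Ruzsa--Szemer\'edi graphs in which
the number of layers is superpolynomial in the rank and each layer has size
linear in the rank. The same construction shows that a one-way protocol with
ratio $2/3+\eps$ must send $n^{1-o(1)}$ bits, even when the rank is $n^{o(1)}$.
Hence the ratio $2/3-\eps$ of [Huang, Sellier, SODA 2024] cannot be improved
beyond $2/3$ by any message of size polynomial in the rank and $\log n$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Matroid intersection asks for a largest set that is independent in each of two
given matroids. It includes bipartite matching, branchings and the packing of
spanning trees, and it has been a basic problem of combinatorial optimization
since the work of Edmonds~\cite{Edm70}. The matroids are accessed through
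oracles, and the cost of an algorithm is its number of queries. On a static
ground set of $n$ elements, approximation is well understood. Chakrabarty et
al.~\cite{CLSSW19} find a $(1-\eps)$-approximation with $O(\eps^{-1}n\log n)$
rank queries, and near-linear bounds are now known for independence queries as
well~\cite{BT25,HK26}.

When elements are inserted and deleted, one hopes to pay much less than $n$ per
update. For bipartite matching this is possible at every accuracy. With $n$
denoting the number of edges, Gupta and Peng~\cite{GP13} maintain a
$(1-\eps)$-approximation in $O(\eps^{-2}\sqrt n)$ time per update, by
periodically solving the problem on a small core subgraph. Bernstein and
Stein~\cite{BS15} reach ratio $2/3-\eps$ in $O_\eps(n^{1/4})$ time using
edge-degree constrained subgraphs.

Huang and Sellier~\cite{HS24} extended the latter subgraphs to matroid
intersection. They obtained ratio $2/3-\eps$ for one-way communication and for
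random-order streams, and they raised dynamic matroid intersection as a direction
for further work. The related dynamic results that we know of concern other
questions. Buchbinder et al.~\cite{BGHKS24} bound the number of changes to the
solution when the parts of a partition matroid arrive online. Blikstad et
al.~\cite{BMNT23} use dynamic oracles to speed up static algorithms. The query
lower bounds of Chen and Peng~\cite{CP22} and of Hajiaghayi et al.~\cite{HMMY26}
are for submodular objectives. We know of no published algorithm with sublinear
update cost for a ratio above $1/2$, and of no published polynomial lower bound
for any constant ratio.

So which ratios can be maintained with $n^{1-\Omega(1)}$ queries per update? In
particular, is every ratio below $1$ attainable, as it is for matching? We
answer these questions for every constant ratio other than $2/3$ itself. The
main result is negative.

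\begin{theorem}
\label{thm:lower}
Fix $\eps\in(0,1/3)$. Every randomized fully dynamic algorithm that maintains a
$(2/3+\eps)$-approximate common independent set, in expectation, makes at least
$n/(\log n)^{O(\log^* n)}$ expected amortized rank queries per update on some
input. This holds even if the update sequence is known in advance and the
algorithm may query absent elements.
\end{theorem}

A rank query can simulate an independence query, so the theorem covers both
oracles. Running the static algorithm after each update matches it up to a
factor $n^{o(1)}$. Below $2/3$, sublinear cost is possible.

\begin{theorem}
\label{thm:upper}
For every $\eps\in(0,1/2)$, there is a randomized fully dynamic algorithm that
always maintains a $(2/3-\eps)$-approximate common independent set. Against an
oblivious adversary, it makes $O(\eps^{-3}\sqrt n\log^2 n)$ expected amortized
rank queries per update.
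\end{theorem}

The algorithm, given in Section~\ref{sec:upper}, recomputes lazily on a core as
in~\cite{GP13}. Its core consists of a random sample together with the elements
that a few weighted covers of the sample fail to span.

The lower bound, given in Section~\ref{sec:lower}, shows that above $2/3$ no
small core exists. For graphs, the known obstruction at $2/3$ comes from
Ruzsa--Szemer\'edi graphs, which decompose into many large induced matchings.
Goel, Kapralov and Khanna~\cite{GKK12} used them to show that a one-way protocol
with ratio above $2/3$ needs $r^{1+\Omega(1/\log\log r)}$ bits on graphs with
$r$ vertices per side. No graph can give much more than $r^2$, since it has at
most $r^2$ edges. We construct matroids of rank $r$ with superpolynomially many
analogues of induced matchings, each of size $\Omega(r)$. This also gives our
last result.

\begin{theorem}
\label{thm:oneway}
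Fix $\eps\in(0,1/3)$. For all large $n$ there are two matroids on at most $n$
elements, of rank at most $(\log n)^{O(\log^* n)}$, with the following property.
Suppose that Alice and Bob both know the matroids and hold disjoint sets of
elements. After one message from Alice, Bob must output a common independent
subset of the union that is $(2/3+\eps)$-approximate in expectation. Then Alice
must send $n/(\log n)^{O(\log^* n)}$ bits, even with public randomness. The same
bound holds for the memory of a single-pass streaming algorithm.
\end{theorem}

For ratio $2/3-\eps$, a message of $O(r/\eps)$ elements suffices~\cite{HS24}.
Thus on these matroids the message length jumps from $n^{o(1)}$ to $n^{1-o(1)}$
at the ratio $2/3$.

\section{Preliminaries}
\label{sec:prelim}

Let $M_1,M_2$ be matroids on a set $V$ of at most $n$ elements, with rank
functions $r_1,r_2$ and closure operators $\cl_1,\cl_2$. For $X\subseteq V$, let
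$\mu(X)$ be the largest size of a common independent subset of $X$.

In the dynamic problem, the set $X$ of present elements is initially empty, and
an update inserts or deletes one element. The algorithm must hold a common
independent set $I\subseteq X$ at all times. It is $\alpha$-approximate in
expectation if $\mathbf E|I|\ge\alpha\mu(X)$ after every update. An oblivious
adversary fixes the matroids and the updates beforehand. We count only oracle
queries.

A \emph{polymatroid} on $E$ is a monotone submodular function
$f:2^E\to\mathbb Z$ with $f(\emptyset)=0$. Its \emph{rank} is $f(E)$, and we
write $f(S\mid T)=f(S\cup T)-f(T)$. A set $I$ is \emph{free over $F$ in $f$} if
$f(I'\mid F)\ge|I'|$ for all $I'\subseteq I$. The \emph{direct sum} of
polymatroids $f_i$ on disjoint sets $E_i$ is $S\mapsto\sum_i f_i(S\cap E_i)$,
and we call the $E_i$ its \emph{blocks}. We use the following known results.

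\begin{lemma}[\cite{Edm70}]
\label{lem:edmonds}
(a) $\mu(X)$ is the minimum of $r_1(S_1)+r_2(S_2)$ over partitions
$X=S_1\cup S_2$.
(b) For a polymatroid $f$, the sets that are free over $\emptyset$ are the
independent sets of a matroid.
\end{lemma}

\begin{lemma}[\cite{CLSSW19}]
\label{lem:static}
There is an algorithm \textsc{Static} that, given $H\subseteq V$, finds a common
independent subset of $H$ of size at least $(1-\eps)\mu(H)$ with
$O(\eps^{-1}|H|\log n)$ rank queries.
\end{lemma}

\begin{lemma}[\cite{Jia22}]
\label{lem:sfm}
A submodular function on $N\ge2$ elements can be minimized with $O(N^2\log N)$
evaluations.
\end{lemma}

The algorithm behind Lemma~\ref{lem:sfm} takes exponential time between queries.
If polynomial time is wanted, one can use the method of~\cite{LSW15}, which
makes $O(N^2\log(NM))$ evaluations for integer values bounded by $M$.

\begin{lemma}[\cite{KS92,Raz92,KNR99}]
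\label{lem:comm}
With public randomness and error at most $1/3$, each of the following tasks needs
$\Omega(N)$ bits of communication.
(a) \emph{Disjointness:} Alice and Bob hold subsets of $[N]$ and decide whether
they intersect.
(b) \emph{Index:} Alice holds $u\in\{0,1\}^N$, Bob holds $i\in[N]$, and Bob
outputs $u_i$ after one message from Alice.
\end{lemma}

\section{$(2/3-\eps)$-Approximation Using a Sampled Core}
\label{sec:upper}

\subsection{Overview}

One update changes $\mu(X)$ by at most one, so a good solution $I$ stays good for
$\eps|I|$ updates. It is therefore enough to keep a core of about $|I|\sqrt n$
elements that contains a $(2/3-\eps)$-approximation, and to run \textsc{Static}
on it that often.

We build the core from a sample $R$ taken at rate about $1/\sqrt n$. For several
weights $z$ we find a cheapest cover of $R$, where rank in $M_1$ costs $z$ and
rank in $M_2$ costs $1$. Few elements escape the spans of these covers, and we
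keep all that do. The core remains valid until a sampled element is deleted,
which typically takes about $\sqrt n$ updates.

The covers play the role of the densities in~\cite{HS24}, and the escaping
elements play the role of the underfull edges of Bernstein~\cite{Ber20}. Bounding
their number by a union bound over covers follows Assadi~\cite{Ass24} and
Quanrud~\cite{Qua24}. We give direct proofs of the statements that we need.

\subsection{The Core}

Assume that $1/\eps$ is an integer, and put $K=3/\eps$ and $z_i=(1+i\eps)/2$ for
$0\le i\le K$. Then $z_0=1/2$, $z_K=2$ and $z_{i+1}\le(1+\eps)z_i$. Given
$R\subseteq V$, let $A_i\subseteq R$ minimize the submodular function
\[
h_i(A)=z_i\,r_1(A)+r_2(R\setminus A),
\]
and put $B_i=R\setminus A_i$. We may take $A_0\supseteq\dots\supseteq A_K$.
Indeed, if $A$ minimizes $h_i$ and $A'$ minimizes $h_{i+1}$, then
\[
h_{i+1}(A\cap A')-h_{i+1}(A')\le h_{i+1}(A)-h_{i+1}(A\cup A')
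\le h_i(A)-h_i(A\cup A')\le0,
\]
so $A'$ can be replaced by $A\cap A'$.

\begin{definition}
An element is \emph{exposed} if it lies outside $\cl_1(A_i)\cup\cl_2(B_i)$ for
some $i$.
\end{definition}

\begin{lemma}
\label{lem:core}
If $R\subseteq H\subseteq X$ and $H$ contains all exposed elements of $X$, then
$\mu(H)\ge(2/3-\eps)\mu(X)$.
\end{lemma}

\begin{proof}
Partition $H$ into $S_1,S_2$ with $r_1(S_1)+r_2(S_2)=\mu(H)$. Take an optimal
solution in $X$. Deleting at most $r_1(S_1)$ of its elements makes it free over
$S_1$ in $r_1$, and likewise for $S_2$ and $r_2$. This leaves a set $O$ that is
free over both, with $|O|\ge\mu(X)-\mu(H)$. It is disjoint from $H$, so none of
its elements is exposed. For $o\in O$ define
\[
\alpha(o)=\max\{z_i: o\in\cl_1(A_i)\},\qquad
\beta(o)=\max\{1/z_i: o\in\cl_2(B_i)\},
\]
where an empty maximum is $0$. If $\alpha(o)=0$, then $o\in\cl_2(B_0)$ and
$\beta(o)=2$. If $\alpha(o)=z_i$ with $i<K$, then $o\in\cl_2(B_{i+1})$ and
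$\beta(o)\ge1/((1+\eps)z_i)$. Otherwise $\alpha(o)=2$. Since $z+1/z\ge2$, in
every case
\begin{equation}
\label{eq:ab}
\alpha(o)+\beta(o)\ge 2/(1+\eps).
\end{equation}

We claim that $\sum_o\alpha(o)\le r_2(S_2)$. Put $A_{K+1}=\emptyset$, and let
\[
D_i=(A_i\setminus A_{i+1})\cap S_2,\qquad p_i=r_1(A_i\mid A_{i+1}\cup S_1).
\]
As $A_i\setminus D_i\subseteq A_{i+1}\cup S_1$, submodularity gives
$r_1(D_i\mid A_i\setminus D_i)\ge p_i$. The inequality
$h_i(A_i)\le h_i(A_i\setminus D_i)$ therefore yields
\[
z_ip_i\le r_2(D_i\mid B_i)\le r_2(D_i\mid D_0\cup\dots\cup D_{i-1}).
\]
Summing gives $\sum_i z_ip_i\le r_2(S_2)$. The elements with $\alpha(o)\ge z_i$
lie in $\cl_1(A_i)$ and are free over $S_1$. Their number is thus at most
$r_1(A_i\mid S_1)=\sum_{l\ge i}p_l$. With $z_{-1}=0$, we obtain
\[
\sum_o\alpha(o)\le\sum_i(z_i-z_{i-1})\sum_{l\ge i}p_l=\sum_i z_ip_i\le r_2(S_2).
\]

The sets $B_K\supseteq\dots\supseteq B_0$ minimize
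$z_i^{-1}r_2(B)+r_1(R\setminus B)$, so the same argument gives
$\sum_o\beta(o)\le r_1(S_1)$. By~\eqref{eq:ab},
$(1+\eps)\mu(H)\ge2(\mu(X)-\mu(H))$. Hence
$\mu(H)\ge2\mu(X)/(3+\eps)\ge(2/3-\eps)\mu(X)$.
\end{proof}

\begin{lemma}
\label{lem:sample}
Let $R$ contain each element of $X$ independently with probability $1/T$. With
probability at least $1-2n^{-3}$, the number of exposed elements of $X$ is
$O(\eps^{-1}(\mu(R)+1)T\log n)$.
\end{lemma}

\begin{proof}
Call a pair $I_1,I_2\subseteq X$ of total size $s$ \emph{bad} if more than
$3(s+1)T\ln n$ elements of $X$ lie outside $\cl_1(I_1)\cup\cl_2(I_2)$. The sample
misses all these elements with probability at most $n^{-3(s+1)}$, and there are
at most $(2n)^s$ pairs of total size $s$. So, except with probability $2n^{-3}$,
no bad pair has $R\subseteq\cl_1(I_1)\cup\cl_2(I_2)$.

Comparing $(A_i,B_i)$ with an optimal partition of $R$ from
Lemma~\ref{lem:edmonds}(a) shows that $r_1(A_i)+r_2(B_i)\le2\mu(R)$, because
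$z_i\in[1/2,2]$. Now take $I_1,I_2$ to be bases of $A_i,B_i$, and sum over the
$K+1$ values of $i$.
\end{proof}

\subsection{Algorithm}

Let $T=\lceil\sqrt n\rceil$, where $n\ge2$. The algorithm works in phases. It
stores the sample $R$, the core $H$ and the solution $I$, all initially empty,
and a counter $c$, initially $0$. Figure~\ref{fig:update} shows the update
routine. It queries only present elements.

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.92\textwidth}
\textsc{Update}$(e)$
\begin{enumerate}
\item If $e$ is inserted, add it to $H$. If $e$ is deleted, remove it from $H$
and $I$.
\item If an element of $R$ was deleted, or this is the $T$-th update of the
phase, start a new phase. Sample a new $R\subseteq X$ at rate $1/T$ and compute
$A_0,\dots,A_K$. Let $H$ consist of $R$ and the exposed elements of $X$, and set
$c\gets0$.
\item Set $c\gets c-1$. If $c<0$, set $I\gets\textsc{Static}(H)$ and
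$c\gets\lfloor\eps|I|\rfloor$.
\end{enumerate}
\end{minipage}}
\caption{Maintaining a $(2/3-3\eps)$-approximation.}
\label{fig:update}
\end{figure}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We prove ratio $2/3-3\eps$ for $\eps\le1/6$, which suffices after rescaling.
Lemma~\ref{lem:core} applies at every call to \textsc{Static}, so the call
returns $I$ with $|I|\ge(2/3-2\eps)\mu(X)$. This set is reused for at most
$\eps\mu(X)$ updates. Each of them lowers $|I|-(2/3-3\eps)\mu(X)$ by at most one,
so this quantity stays nonnegative.

To start a phase we solve $K+1$ submodular minimizations on $R$ and test each
element for exposure. Since $\mathbf E|R|^2\le2n$, this costs
$O(\eps^{-1}n\log n)$ queries in expectation. A call to \textsc{Static} costs
$O(\eps^{-1}\log n)$ queries per element of $H$. We charge these in three parts.
\begin{itemize}
\item The at most $T$ elements inserted during the phase cost
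$O(\eps^{-1}T\log n)$ per update.
\item The sample costs $O(T\cdot\mathbf E|R|\cdot\eps^{-1}\log n)
=O(\eps^{-1}n\log n)$ per phase in expectation.
\item Suppose the bound of Lemma~\ref{lem:sample} holds. At each call we have
$\mu(R)\le\mu(H)\le2|I|$, so the remaining elements cost
$O(\eps^{-2}(|I|+1)T\log^2n)$. Unless the call is the last of its phase, the next
one comes $\lfloor\eps|I|\rfloor+1\ge\eps(|I|+1)/2$ updates later. This gives
$O(\eps^{-3}T\log^2n)$ per update. The last call, and the event that
Lemma~\ref{lem:sample} fails, add $O(\eps^{-1}n\log n)$ per phase in expectation.
\end{itemize}

The first phase starts from the empty set. It has no per-phase charges, and the
second phase does not begin before update $T$. The updates are fixed in advance.
So, conditioned on the past, each new sample avoids the next $T$ updates with
probability at least $(1-1/T)^T\ge1/4$. A sequence of $u$ updates therefore has
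$O(u/T)$ further phases in expectation, and the bound follows.
\end{proof}

\section{A Near-Linear Lower Bound Above $2/3$}
\label{sec:lower}

\subsection{Overview}

We reduce from disjointness. Alice builds $M_1$ and Bob builds $M_2$, so that one
query costs $O(\log n)$ bits. This way of proving query bounds for matroid
intersection is due to Harvey~\cite{Har08}.

The players' inputs are split into $t$ rows, each with $\Theta(t)$ positions. Row
$j$ determines a set $F_j$ for Alice and a set $G_j$ for Bob, each of rank about
$m$. If the inputs are disjoint in row $j$, these two sets cover the ground set.
Otherwise some $m$ elements are free over both. As in~\cite{GKK12}, we add about
$2m$ auxiliary elements that use up $F_j$ and $G_j$. The optimum is then about
$2m$ in the first case and $3m$ in the second. So $O(m)$ updates test a whole
row, and we need $m$ to be much smaller than $t$.

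We build this structure in three steps. The first has $m=1$ and rank
$O(\log^3t)$. The second reduces the ratio of rank to $m$ from $L$ to
$O(\log^2L)$. The new ratio carries no other loss from earlier rounds, so
repeating this step reaches an absolute constant. The third step brings the ranks
of $F_j$ and $G_j$ down to $(1+\eps)m$.

\subsection{Two Compression Lemmas}

Both lemmas lower the rank of a polymatroid while keeping sets free over the
prescribed sets. The first applies when few blocks are common to many of these
sets.

\begin{lemma}
\label{lem:first}
Let $\rho$ be a direct sum of polymatroids, let $F_1,\dots,F_t$ be subsets of its
ground set, and let $k,m,w$ be positive integers. Suppose that for any $k$
distinct indices, the blocks meeting all $k$ corresponding sets have total rank
at most $w$. Then there is a polymatroid $f$ on the same ground set, of rank at
most $k(w+km+2m)$, such that for all $j$ and $I$,
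\[
f(I\mid F_j)\ge\min\{m,\rho(I\mid F_j)\}.
\]
\end{lemma}

\begin{proof}
Put $\theta=w+km$ and $\kappa=k\theta+2km$. Call $S$ \emph{large} if
$\rho(S)>\theta$, and \emph{small} otherwise. Say that $S$ is \emph{near} $j$ if
$\rho(S\mid F_j)<m$. In that case, the part of $S$ in blocks disjoint from $F_j$
has rank less than $m$. A set near $k$ indices thus has rank at most $km+w$, so a
large set is near fewer than $k$ indices. Define
\[
\psi(S)=\kappa-\sum_{j=1}^t\bigl(m-\min\{m,\rho(S\mid F_j)\}\bigr).
\]
This function is monotone, submodular and at most $\kappa$. For large $S$ and any
$T$, only the indices near $S$ contribute to $\kappa-\psi(S)$ or to
$\psi(S\cup T)-\psi(S)$. Hence
\begin{equation}
\label{eq:psi}
\psi(S)\ge\kappa-km,\qquad \psi(S\cup T)-\psi(S)\le k\rho(T\mid S).
\end{equation}
Set
\[
f(S)=\begin{cases}
k\rho(S)&\text{if $S$ is small,}\\
\min\{k\rho(S),\psi(S)\}&\text{if $S$ is large.}
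\end{cases}
\]
Then $f(\emptyset)=0$, $f\le k\rho$ and $f\le\kappa$. The function $f$ is
monotone, because $k\rho$ and $\psi$ are monotone and $k\theta\le\kappa-km$.

We check that $f(S)+f(T)\ge f(S\cup T)+f(S\cap T)$. If $f$ equals $k\rho$ on both
$S$ and $T$, this follows from $f\le k\rho$. Otherwise we may assume that $S$ is
large and $f(S)=\psi(S)$. There are three cases.
\begin{itemize}
\item $f(T)=k\rho(T)$. By~\eqref{eq:psi},
\[
f(S\cup T)\le\psi(S)+k\rho(T\mid S)\le f(S)+k\rho(T)-k\rho(S\cap T)
\le f(S)+f(T)-f(S\cap T).
\]
\item $T$ is large, $f(T)=\psi(T)$, and $S\cap T$ is large. Then $f\le\psi$ on
$S\cup T$ and on $S\cap T$, and we use the submodularity of $\psi$.
\item $T$ is large, $f(T)=\psi(T)$, and $S\cap T$ is small. Then
\[
f(S)+f(T)\ge2\kappa-2km=\kappa+k\theta\ge f(S\cup T)+f(S\cap T).
\]
\end{itemize}

Finally let $S=F_j\cup I$. If $f(S)=k\rho(S)$, then
$f(I\mid F_j)\ge k\rho(I\mid F_j)$. Otherwise $S$ is large and $f(S)=\psi(S)$. If
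$F_j$ is large, then $f(I\mid F_j)\ge\psi(S)-\psi(F_j)$. The $j$-th term
contributes $\min\{m,\rho(I\mid F_j)\}$ to this difference, and the other terms
contribute nonnegatively. If $F_j$ is small, then
$f(I\mid F_j)\ge\kappa-km-k\theta\ge m$.
\end{proof}

The second lemma assumes that pairwise overlaps are small, and it makes the
prescribed sets themselves cheap. It is a polymatroid variant of the truncated
matroids of Balcan and Harvey~\cite{BH18}.

\begin{lemma}
\label{lem:second}
Let $\rho$ be a direct sum of polymatroids of rank at most $\Lambda$ each. For
$j\in[t]$, let $C_j$ be a collection of blocks and let
$X_j\subseteq\bigcup C_j$. Let $0<\eta\le1$, and let $m$ and $\eta m$ be positive
integers. Suppose that $\Lambda|C_i\cap C_j|\le\eta^2m/10$ for all $i\ne j$. Then
there is a polymatroid $f$ on the same ground set, of rank at most $(1+\eta)m$,
such that for all $j$ and all $I\subseteq\bigcup C_j$,
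\[
f(X_j)\le\eta m,\qquad f(I\mid X_j)\ge\min\{m,\rho(I\mid X_j)\}.
\]
\end{lemma}

\begin{proof}
Put $a=\eta m$, $\kappa=a+m$, $w=\eta^2m/10$ and $q=\lceil2\kappa/a\rceil$. Then
$q\le5/\eta$, so $2qw\le a$. For any sets $Y_j\subseteq\bigcup C_j$,
\begin{equation}
\label{eq:overlap}
\rho\Bigl(\bigcup_{j\in J}Y_j\Bigr)\ge\sum_{j\in J}\rho(Y_j)-\binom{|J|}{2}w .
\end{equation}
Indeed, in a block belonging to $l\ge1$ of the collections, the sum of the ranks
exceeds the rank of the union by at most $(l-1)\Lambda\le\binom l2\Lambda$.

Below, $J$ ranges over subsets of $\{j:\rho(X_j)\ge a\}$. Define
\[
v(S,J)=\rho\Bigl(S\cup\bigcup_{j\in J}X_j\Bigr)-\sum_{j\in J}(\rho(X_j)-a),
\qquad
f(S)=\min\Bigl\{\kappa,\ \min_{|J|\le q}v(S,J)\Bigr\}.
\]
For $|J|\le2q$, inequality~\eqref{eq:overlap} gives
$v(S,J)\ge a|J|-\binom{|J|}2w\ge a|J|/2$. Thus $f(\emptyset)=0$, and
$v(S,J)\ge\kappa$ when $q<|J|\le2q$. It follows that $f(S)\le v(S,J)$ whenever
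$|J|\le2q$.

Clearly $f$ is monotone. If $f(S)=\kappa$ or $f(T)=\kappa$, the submodular
inequality for $S,T$ follows from monotonicity and $f\le\kappa$. Otherwise
$f(S)=v(S,J)$ and $f(T)=v(T,J')$ with $|J|,|J'|\le q$, and
\[
v(S,J)+v(T,J')\ge v(S\cup T,J\cup J')+v(S\cap T,J\cap J')
\ge f(S\cup T)+f(S\cap T).
\]
So $f$ is a polymatroid.

Let $a_j=\min\{a,\rho(X_j)\}$. Taking $J=\emptyset$ or $J=\{j\}$ shows that
$f(X_j)\le a_j$. For any $J$ with $|J|\le q$, let $l=|J\setminus\{j\}|$.
Applying~\eqref{eq:overlap} to $X_j\cup I$ and the other $l$ sets gives
\[
v(X_j\cup I,J)\ge a_j+\rho(I\mid X_j)+al-\binom{l+1}2w\ge a_j+\rho(I\mid X_j).
\]
Since also $\kappa\ge a_j+m$, the bound on $f(I\mid X_j)$ follows.
\end{proof}

\subsection{Constant Ratio of Rank to Gap}

From now on $t$ is sufficiently large. We divide blocks between the two players
using arrays of the following kind.

\begin{lemma}
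\label{lem:array}
Let $b,c,k$ be positive integers with $b\ge150\ln t$, $c\ge2k\ln t$ and
$c\ge e^2b(2/3)^k$. There is a $t\times b$ array over $\{\tF,\tG,*\}$ in which
each row has at least $b/4$ stars, and in which, for any $k$ distinct rows, at
most $c$ columns avoid $\tF$ in those rows and at most $c$ columns avoid $\tG$ in
those rows.
\end{lemma}

\begin{proof}
Choose the entries independently and uniformly. By Hoeffding's inequality, some
row has too few stars with probability at most $te^{-b/72}\le1/t$. The second
condition fails with probability at most
\[
2t^k\binom bc(2/3)^{kc}\le2t^k\bigl(eb(2/3)^k/c\bigr)^c\le2t^ke^{-c}\le2/t .
\qedhere
\]
\end{proof}

Fix such an array $\omega$ with $b=t$, $k=k_0:=\lceil\log_{3/2}t\rceil$ and
$c=c_0:=\lceil2k_0\ln t\rceil$. Let $\Sigma\subseteq[t]\times[t]$ be the set of
positions of its stars, so $|\Sigma|\ge t^2/4$. The inputs of Alice and Bob will
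be sets $x,y\subseteq\Sigma$.

\begin{definition}
\label{def:scheme}
A \emph{scheme} with \emph{multiplicity} $D$ and \emph{gap} $m\ge1$ has ground
set $E=[t]\times[D]$, where the first coordinate of an element is its
\emph{label}. It assigns to each $x\subseteq\Sigma$ a polymatroid $f$ on $E$ and
sets $F_1,\dots,F_t\subseteq E$. It assigns to each $y\subseteq\Sigma$ a
polymatroid $g$ on $E$ and sets $G_1,\dots,G_t\subseteq E$. For all $x,y$ and all
$j,\ell\in[t]$, the following must hold.
\begin{itemize}
\item[(S1)] If $(j,\ell)\notin x\cap y$, every element with label $\ell$ lies in
$F_j\cup G_j$.
\item[(S2)] If $(j,\ell)\in x\cap y$, some set of $m$ elements with label $\ell$
is free over $F_j$ in $f$ and free over $G_j$ in $g$.
\end{itemize}
The \emph{rank} of the scheme is the largest rank of any of its polymatroids.
\end{definition}

Note that $m\le D$. In the constructions below, a copy of an element keeps its
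label. Also, $f$ and the $F_j$ are always built from $x$ alone, and $g$ and the
$G_j$ from $y$ alone.

\begin{lemma}
\label{lem:base}
There is a scheme with multiplicity $1$, gap $1$ and rank $O(\log^3t)$.
\end{lemma}

\begin{proof}
Identify $E$ with $[t]$, and put
\[
F_j=\{\ell:\omega_{j\ell}=\tF\text{ or }(j,\ell)\in\Sigma\setminus x\},\qquad
G_j=\{\ell:\omega_{j\ell}=\tG\text{ or }(j,\ell)\in\Sigma\setminus y\}.
\]
Then (S1) holds. Let $\rho(S)=|S|$, with single elements as blocks. Any $k_0$ of
the sets $F_j$ share at most $c_0$ elements, since $F_j$ avoids the columns
marked $\tG$ in row $j$. Apply Lemma~\ref{lem:first} with $k=k_0$, $w=c_0$ and
$m=1$ to obtain $f$, and obtain $g$ from the $G_j$ in the same way. Both have
rank $O(\log^3t)$. If $(j,\ell)\in x\cap y$, then $\ell\notin F_j\cup G_j$, so
$\{\ell\}$ satisfies (S2).
\end{proof}

\begin{lemma}
\label{lem:amplify}
Suppose there is a scheme with multiplicity $D$, gap $m$ and rank at most $Lm$,
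where $L\ge75$ is an integer. Let $k=\lceil\log_{3/2}(e^2L)\rceil$. Then there is
a scheme with multiplicity $O(DLk\log t)$, some gap $m'$, and rank at most
$k(k+6)m'$.
\end{lemma}

\begin{proof}
Take an array $\omega'$ from Lemma~\ref{lem:array} with this $k$,
$c=\lceil2k\ln t\rceil$ and $b=Lc$. The new ground set consists of $b$ blocks,
each a copy of $E$. In block $i$, define the new sets by
\[
(F'_j,G'_j)=\begin{cases}
(E,\emptyset)&\text{if }\omega'_{ji}=\tF,\\
(\emptyset,E)&\text{if }\omega'_{ji}=\tG,\\
(F_j,G_j)&\text{if }\omega'_{ji}=*.
\end{cases}
\]
Then (S1) holds. Let $m'=\lceil b/4\rceil m$, and let $\rho$ be the direct sum of
$b$ copies of $f$. The blocks that meet $k$ given sets $F'_j$ have total rank at
most $cLm=bm\le4m'$. Lemma~\ref{lem:first}, with parameters $k$, $m'$ and
$w=4m'$, gives a polymatroid $f'$ of rank at most $k(k+6)m'$. Define $g'$
symmetrically.

If $(j,\ell)\in x\cap y$, copy the set from (S2) into $\lceil b/4\rceil$ blocks
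starred in row $j$. The union has $m'$ elements and is free over $F'_j$ in
$\rho$. By Lemma~\ref{lem:first} it is free over $F'_j$ in $f'$. Likewise it is
free over $G'_j$ in $g'$.
\end{proof}

\begin{lemma}
\label{lem:constant}
For an absolute integer constant $L$, there is a scheme with multiplicity
$(\log t)^{O(\log^*t)}$, some gap $m$, and rank at most $Lm$.
\end{lemma}

\begin{proof}
Start from Lemma~\ref{lem:base} and apply Lemma~\ref{lem:amplify} repeatedly. One
round replaces a bound $\lambda$ on the ratio of rank to gap by
$O(\log^2\lambda)$. While $\lambda$ exceeds a suitable absolute constant, each
round decreases it, and two rounds bring it below $\log\lambda$. So $O(\log^*t)$
rounds reach that constant. Each round multiplies the multiplicity by
$O(\log^5t)$.
\end{proof}

\subsection{Reaching the Ratio $2/3$}

We now place copies of this scheme on the edges of a bipartite graph. For each
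$j$, about half of the vertices on each side will be \emph{open}. The edges
between open vertices will form a sparse subgraph, and at any one vertex the
relevant blocks for different $j$ will barely overlap. Lemma~\ref{lem:second}
then makes $F_j$ and $G_j$ cheap at open vertices.

\begin{lemma}
\label{lem:tight}
Fix $\eps\in(0,1/3)$. There is a scheme with multiplicity
$(\log t)^{O(\log^*t)}$, some gap $m'$, and rank at most $3m'$, whose
polymatroids $f',g'$ and sets $F'_j,G'_j$ always satisfy
\[
f'(F'_j)\le(1+\eps)m',\qquad g'(G'_j)\le(1+\eps)m'.
\]
\end{lemma}

\begin{proof}
Start from the scheme of Lemma~\ref{lem:constant}, with gap $m$ and rank at most
$\Lambda=Lm$.

\emph{Parameters.} Choose a constant $\eta\le\eps/30$ with $1/\eta$ an integer,
and put
\[
\gamma=\frac{\eta^2}{20L},\qquad \delta=\gamma^2,\qquad s=\frac1{\eta^3\delta}.
\]
Let $h$ be the least multiple of $1/\eta$ with $h\ge6\delta^{-1}\ln t$, and put
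$d=h/\delta$ and $d'=h/\gamma$. There are $h$-element sets
$U_1,\dots,U_t\subseteq[d]$ and $U'_1,\dots,U'_t\subseteq[d']$ such that, for
$i\ne j$,
\[
|U_i\cap U_j|\le2\delta h,\qquad |U'_i\cap U'_j|\le2\gamma h.
\]
To see this, split $[d]$ into $h$ groups of size $1/\delta$, and let each $U_j$
pick a random point from every group. By the Chernoff bound, a given pair
violates the inequality with probability at most $e^{-\delta h/3}\le t^{-2}$. The
sets $U'_j$ are obtained in the same way.

\emph{The graph.} The right vertices are the words $v\in[d]^s$. A left vertex is
such a word with one coordinate erased, so there are $sd^{s-1}$ left vertices.
The edge $(v,i)$ joins $v$ to the word obtained by erasing coordinate $i$. On
each edge we place $d'$ blocks $(v,i,z)$, for $z\in[d']$, each a copy of $E$.
Since $s$ is a constant and $d,d'=O(\log t)$, the multiplicity grows by the
factor $sd^sd'=(\log t)^{O(1)}$.

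Fix $j$. The \emph{count} of a vertex is the number of its coordinates that lie
in $U_j$. A left vertex is \emph{open} if its count is even. A right vertex is
\emph{open} if its count is odd and at most $(1+\eta)\delta s$. All other
vertices are \emph{closed}. If both ends of $(v,i)$ are open, then $v_i\in U_j$.
A block $(v,i,z)$ is \emph{active} if both ends of its edge are open and
$z\in U'_j$. Define $F'_j$ and $G'_j$ as follows.
\begin{itemize}
\item $F'_j$ contains every block whose left end is closed, every inactive block
with both ends open, and the copy of $F_j$ in every active block.
\item $G'_j$ contains every block whose right end is closed, and the copy of
$G_j$ in every active block.
\end{itemize}
Every inactive block lies inside $F'_j$ or $G'_j$, so (S1) holds.

\emph{Left vertices.} At each left vertex, take the direct sum of the copies of
$f$ on its blocks. If the vertex is open for $j$, let $X_j$ be the part of $F'_j$
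at this vertex, and let $C_j$ consist of its blocks $(v,i,z)$ with $v_i\in U_j$.
These blocks contain $X_j$. If the vertex is closed for $j$, let $X_j$ and $C_j$
be empty. Put $m_1=h^2m$. For $j\ne j'$,
\[
\Lambda|C_j\cap C_{j'}|\le Lm\cdot2\delta h\cdot d'=2\gamma L\,m_1=\eta^2m_1/10.
\]
Apply Lemma~\ref{lem:second} with parameters $m_1$ and $\eta$. Let $f'$ be the
direct sum of the resulting polymatroids over all left vertices.

\emph{Right vertices.} At each right vertex, take the direct sum of the copies of
$g$. If the vertex is open for $j$, let $X_j$ be the part of $G'_j$ at this
vertex, and let $C_j$ consist of its active blocks. Otherwise let both be empty.
The blocks of $C_j$ lie on at most $(1+\eta)\delta s$ edges. Put
$m_2=(1+\eta)\delta s\cdot hm$. For $j\ne j'$,
\[
\Lambda|C_j\cap C_{j'}|\le Lm\cdot(1+\eta)\delta s\cdot2\gamma h=\eta^2m_2/10.
\]
Apply Lemma~\ref{lem:second} with parameters $m_2$ and $\eta$. Let $g'$ be the
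direct sum over all right vertices. Our choice of $h$ and $s$ makes $m_1$, $m_2$,
$\eta m_1$ and $\eta m_2$ integers, as the lemma requires.

\emph{Ranks.} Let $N=sd^{s-1}m_1$. Since $h=\delta d$, we have
$N=d^s\cdot\delta s\cdot hm$ and $d^sm_2=(1+\eta)N$. So both $f'$ and $g'$ have
rank at most $(1+\eta)^2N$.

The count of a uniformly random left vertex is binomial with parameters $s-1$ and
$\delta$. It is odd with probability $(1-(1-2\delta)^{s-1})/2\le1/2$. The count
of a uniformly random right vertex is odd with probability
$(1-(1-2\delta)^s)/2\ge1/2-\eta$. By Chebyshev's inequality, it differs from
$\delta s$ by more than $\eta\delta s$ with probability at most
$1/(\eta^2\delta s)=\eta$. Hence at least a fraction $1/2-2\eta$ of the right
vertices are open and have count at least $(1-\eta)\delta s$.

A closed left vertex contributes at most $(1+\eta)m_1$ to $f'(F'_j)$, and an open
one at most $\eta m_1$. The same holds on the right with $m_2$. Therefore
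\begin{align*}
f'(F'_j)&\le\tfrac12(1+\eta)N+\eta N\le(\tfrac12+5\eta)N,\\
g'(G'_j)&\le(\tfrac12+2\eta)(1+\eta)^2N+\eta(1+\eta)N\le(\tfrac12+5\eta)N.
\end{align*}

\emph{The gap.} Suppose $(j,\ell)\in x\cap y$. Let $I$ be the union, over all
active blocks, of the copies of the set from (S2). It has at most $m_1$ elements
at each left vertex and at most $m_2$ at each right vertex. So
Lemma~\ref{lem:second} shows that $I$ is free over $F'_j$ in $f'$ and over $G'_j$
in $g'$.

If a right vertex $v$ is open and $v_i\in U_j$, then the left end of $(v,i)$ has
even count, and this edge carries $h$ active blocks. Consequently
\[
|I|\ge(\tfrac12-2\eta)d^s\cdot(1-\eta)\delta s\cdot hm\ge(\tfrac12-3\eta)N.
\]
Thus (S2) holds with gap $m'=\lceil(\frac12-3\eta)N\rceil$. Since
$\eta\le\eps/30$, we have $(\frac12+5\eta)N\le(1+\eps)m'$ and
$(1+\eta)^2N\le3m'$.
\end{proof}

\subsection{The Reductions}

Take the scheme of Lemma~\ref{lem:tight} and drop the primes. Let $D$ be its
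multiplicity and $m$ its gap, and put $a=\lfloor(1+\eps)m\rfloor\le2D$. Form $V$
from $E$ by adding disjoint sets $P_j,Q_j$ of $a$ new elements each, for every
$j\in[t]$. Then $|V|\le5tD$.

\begin{lemma}
\label{lem:matroids}
There are matroids $M_1$, depending only on $x$, and $M_2$, depending only on
$y$, on the set $V$ and of rank at most $7D$, with the following property. Let
$j\in[t]$, let $E'$ consist of all elements of $E$ with labels in a set
$S\subseteq[t]$, and let $X=E'\cup P_j\cup Q_j$. If $(j,\ell)\in x\cap y$ for
some $\ell\in S$, then $\mu(X)\ge2a+m$. Otherwise $\mu(X)\le2a$.
\end{lemma}

\begin{proof}
Let $Z,Z'$ be disjoint new sets of size $a$. Extend $f$ to $E\cup Z\cup Z'$ by
$\hat f(T)=f(T\cap E)+|T\setminus E|$. Choose $Z_j\subseteq Z$ of size
$a-f(F_j)$. Map each $e\in E$ to the set $\{e\}$, each element of $P_j$ to the
set $F_j\cup Z_j$, and each element of $Q_j$ to the set $Z'$. For $Y\subseteq V$,
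let $\phi(Y)$ be the value of $\hat f$ on the union of the images of the elements
of $Y$. This is a polymatroid of rank at most $3m+2a\le7D$. Let $M_1$ be its
matroid from Lemma~\ref{lem:edmonds}(b). Define $M_2$ symmetrically from $g$ and
the $G_j$, exchanging the roles of $P_j$ and $Q_j$.

Suppose that $(j,\ell)\in x\cap y$ for some $\ell\in S$, and let $I$ be given by
(S2). For $I'\subseteq I$, $P'\subseteq P_j$ and $Q'\subseteq Q_j$,
\[
\phi(I'\cup P'\cup Q')\ge f(I'\mid F_j)+a\cdot[P'\ne\emptyset]
+a\cdot[Q'\ne\emptyset]\ge|I'|+|P'|+|Q'|.
\]
So $I\cup P_j\cup Q_j$ is independent in $M_1$, and by symmetry in $M_2$.

Otherwise (S1) gives $X\subseteq(F_j\cup P_j)\cup(G_j\cup Q_j)$. The first of
these sets has rank at most $\phi(F_j\cup P_j)=a$ in $M_1$, and the second has
rank at most $a$ in $M_2$. Hence $\mu(X)\le2a$.
\end{proof}

This gives a test with one-sided error. Let $I\subseteq X$ be a random common
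independent set with $\mathbf E|I|\ge(2/3+\eps)\mu(X)$. If $\mu(X)\le2a$, then
$|I|>2a$ never occurs. If $\mu(X)\ge2a+m$, then
$2a\le\frac{2+2\eps}{3+2\eps}\mu(X)\le(2/3+\eps/4)\mu(X)$. Since
$|I|\le\mu(X)$, in this case
\begin{equation}
\label{eq:test}
\Pr[|I|>2a]\ge3\eps/4.
\end{equation}

Let $C$ be a constant with $D\le(\log t)^{C\log^*t}$. Given a large $n$, choose
$t=\lfloor n/(5(\log n)^{C\log^*n})\rfloor$. Then $|V|\le n$.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Consider the following update sequence. First insert $E$. Then, for
$j=1,\dots,t$, insert $P_j\cup Q_j$ and delete it again. The sequence has at most
$9tD$ updates and does not depend on $x$ or $y$. Suppose an algorithm makes at
most $\tau$ expected amortized queries on it, for every pair of matroids.

Alice holds $x$ and Bob holds $y$. Both simulate the algorithm on the matroids of
Lemma~\ref{lem:matroids}, using public random bits. Alice announces the answers
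to queries on $M_1$, and Bob the answers to queries on $M_2$. Each answer takes
$O(\log n)$ bits. They give up after $36\tau tD/\eps$ queries, which by Markov's
inequality happens with probability at most $\eps/4$. They report an intersection
if, for some $j$, the solution has more than $2a$ elements once $P_j\cup Q_j$ has
been inserted.

If $x\cap y=\emptyset$, they never report an intersection. Otherwise,
by~\eqref{eq:test}, they report one with probability at least $\eps/2$. Repeating
$\lceil4/\eps\rceil$ times solves disjointness on $\Sigma$ with error below
$1/3$. Lemma~\ref{lem:comm}(a) gives $\tau tD\,\eps^{-2}\log n=\Omega(t^2)$.
Hence
\[
\tau=\Omega\Bigl(\frac{\eps^2t}{D\log n}\Bigr)
\ge\frac n{(\log n)^{O(\log^*n)}}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oneway}]
Every row of $\omega$ has at least $t/4$ stars. We can therefore greedily choose
$t'=\lfloor t/4\rfloor$ stars $(j_i,\ell_i)$ in distinct rows and distinct
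columns. Let $x=y$ be this set of positions, and fix the matroids of
Lemma~\ref{lem:matroids}.

Given $u\in\{0,1\}^{t'}$, Alice takes all elements whose label is $\ell_i$ for
some $i$ with $u_i=1$. Given an index $i$, Bob takes $P_{j_i}\cup Q_{j_i}$. The
optimum is at least $2a+m$ if $u_i=1$, and at most $2a$ if $u_i=0$.
By~\eqref{eq:test}, $O(1/\eps)$ independent runs of the protocol solve the index
problem with error below $1/3$. By Lemma~\ref{lem:comm}(b), the message has
$\Omega(\eps t)$ bits. A single-pass streaming algorithm yields such a protocol,
with its memory state as the message.
\end{proof}

\section{Conclusion}
\label{sec:conclusion}

In the rank oracle model, every constant ratio below $2/3$ can be maintained with
$\tilde O(\sqrt n)$ queries per update, and every constant ratio above $2/3$
needs $n^{1-o(1)}$. The sublinear $(1-\eps)$-approximations known for dynamic
matching therefore have no counterpart for general matroids.

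We have not determined the cost at ratio exactly $2/3$, or the best exponent for
ratios below it. The query bound of our algorithm assumes an oblivious adversary,
and we do not know whether a deterministic algorithm can match it. Finally, we
make no claim that the hard matroids are representable, so the cost of a
$(1-\eps)$-approximation for linear matroids remains a separate question.

\end{document}
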